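\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\En}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[The volume test on Dirichlet spaces]{Grigor'yan's volume test on arbitrary Dirichlet spaces, and the endpoints of the Braverman--Milatovic--Shubin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

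\begin{document}

\begin{abstract}
We prove that Grigor'yan's volume test for stochastic completeness holds for every regular Dirichlet form without killing, local or not. For general jump processes the known criteria stop at volume growth $e^{Cr\log r}$, whereas the test admits $e^{Cr^2\log r}$ and is optimal. The proof is elliptic. It rests on a growth inequality for subharmonic functions in which the exponent of integrability increases with the radius. The method also gives the rate of escape with its optimal constant, a volume test for the $p$-Laplacian, and a Keller--Osserman theorem without curvature assumptions. Together with a second test, for the growth of Sobolev constants, this extends the positivity conjecture of Braverman, Milatovic and Shubin to $L^\infty$ and $L^1$ under optimal growth conditions.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected Riemannian manifold with volume measure $\m$, and let $1\le q\le\infty$. The \emph{$L^q$-positivity preserving property} of $X$ is the implication
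\[
u\in L^q(X,\m),\quad \Delta u\le u\ \text{ as distributions}\quad\Longrightarrow\quad u\ge0 .
\]
On complete manifolds its status depends on $q$:
\begin{itemize}
\item For $1<q<\infty$ it always holds \cite{PVV}. The case $q=2$ was conjectured by Braverman, Milatovic and Shubin (BMS) \cite{BMS}. G\"uneysu, Pigola, Stollmann and Veronelli \cite{GPSV} proved it on a large class of strongly local Dirichlet spaces. For incomplete manifolds see \cite{PVV,BLV}.
\item For $q=\infty$ it is equivalent to stochastic completeness \cite{BM}, and so it can fail. It holds if the balls $B_r$ about a point pass Grigor'yan's \emph{volume test} \cite{Gr1},
\begin{equation}\label{test}
\int^\infty\frac{r\dd r}{\log \m(B_r)}=\infty .
\end{equation}
\item For $q=1$ it can fail as well \cite{BM}. It holds if $\mathrm{Ric}\ge -C(1+r^2)$ \cite{MV}, which is the hypothesis of Li's $L^1$-Liouville theorem \cite{Li}.
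\end{itemize}
In (\ref{test}) and in the similar tests below, $\log$ stands for $\max(\log,1)$.

Condition (\ref{test}) makes sense on any space with an energy, a measure and a compatible distance. Sturm \cite{St} proved that it implies conservativeness for strongly local Dirichlet forms. His recurrence test and his $L^q$-Liouville theorem have since been extended to nonlocal forms \cite{HKLS}; see also \cite{KLS}. The test (\ref{test}) has been harder to extend. Its proof goes through a uniqueness class for the heat equation, and that uniqueness theorem is false already on $\mathbb Z$ \cite{Hu1}.

For general jump processes, Grigor'yan, Huang and Masamune \cite{GHM} obtained conservativeness when $\liminf \log\m(B_r)/(r\log r)<1/2$. Masamune, Uemura and Wang \cite{MUW} allowed any finite constant and a diffusion part. On graphs the gap to (\ref{test}) was closed by Folz \cite{Fo}, Huang \cite{Hu2}, and Huang, Keller and Schmidt \cite{HKS}. Their proofs replace the edges by intervals or subdivide them, and so they are tied to the discrete setting. To our knowledge, the general case has remained open.

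This leaves three questions:
\begin{itemize}
\item Does (\ref{test}) imply conservativeness for every regular Dirichlet form?
\item Exactly how fast can a symmetric Markov process travel, given only the volume growth?
\item What replaces (\ref{test}) for nonlinear inequalities, and at the endpoint $q=1$?
\end{itemize}

Our main result, Theorem \ref{main}, answers the first question affirmatively. The form may have a diffusion part and jumps of any size. The compatibility of the distance with the form is the one used in \cite{GHM,MUW}.

Theorem \ref{escape} answers the second question for processes with bounded jumps. If $\m(B_r)\le e^{f(r)}$ with $f$ convex, then the exit times $\tau_R$ from the balls satisfy
\[
\tau_R\ge(1-o(1))\int_0^R\frac{\mathrm{d}r}{f'(r)}\qquad\text{almost surely,}
\]
provided the integral diverges. The integral is the travel time of the deterministic motion $\dot r=f'(r)$. For concave $f$ it is replaced by $R^2/f(R)$. In both cases the constant $1$ is attained. Rates of escape were known up to constants on manifolds \cite{Gr2,HQ} and on graphs \cite{HS}, and Vir\'ag \cite{Vi} has sharp hitting time bounds for random walks in the exponential regime.

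As for the third question, Theorem \ref{KO} gives the volume test for the $p$-Laplacian on complete manifolds. Under the same test it proves a Keller--Osserman theorem, in which the solution is subject to no growth condition. The curvature-free results of this kind that we know assume $\liminf r^{-p}\log\m(B_r)<\infty$ and, for unbounded solutions, a nonlinearity of power type \cite{PRS,BMPR}. Finally, Theorem \ref{bms} shows that the spaces of \cite{GPSV} are $L^1$-positivity preserving when (\ref{test}) holds with the Sobolev constant of $B_r$ in place of its volume. All these tests are sufficient conditions. They are optimal as growth conditions, but they do not characterize the properties in question.

Let us indicate the method. If $u\ge0$ and $\Delta u\ge\lambda u$, then $\int_{B_r}u^q$ grows at least like $e^{\kappa r}$, with $\kappa\approx2\sqrt{\lambda(q-1)}$. We let $q$ depend on $r$, in such a way that $\kappa$ is twice the logarithmic growth rate $\sigma$ of the volume. H\"older's inequality connects the different exponents, and the normalized $L^q$-mean of $u$ gains a factor $e^{\lambda/\sigma}$ per unit of radius.

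Jumps usually destroy estimates with steep exponential weights. Here they do not, because $q$ is much larger than $\kappa$. A jump of size $s$ contributes with the wrong sign only if the values of $u$ at its two ends differ by a factor of at most $e^{\kappa s/(q-1)}$, and this is close to one.

Several ingredients are classical. The test functions $u^{q-1}\eta^2$ are those of Yau \cite{Ya}, Karp \cite{Ka} and Sturm \cite{St}, and the exponential weights are Agmon's \cite{Ag}. Large exponents are used in the maximum principles of \cite{PRS}. Interpolation along a jump is borrowed from \cite{Fo,Hu2}, and the use of the logarithmic mean from work on entropy for Markov chains \cite{Ma}. Our argument for $q=1$ refines the $L^1$-Liouville theorems with a pointwise growth bound that go back to Nadirashvili \cite{Na}; see also \cite{St,RS}.

Sections \ref{s2} and \ref{s3} fix the setting and give examples. The growth inequality is proved in Section \ref{s4}, and applied to conservativeness and the rate of escape in Section \ref{s5}. Section \ref{s6} treats nonlinear inequalities, and Section \ref{s7} the endpoints of the BMS conjecture. Optimality is shown in the appendix.

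\section{Regular Dirichlet spaces}\label{s2}

Our reference for this section is \cite{FOT}. Let $X$ be a locally compact separable metrizable space and $\m$ a Radon measure of full support. Let $(\En,\F)$ be a regular Dirichlet form on $L^2(X,\m)$ whose killing measure vanishes. We always use quasi-continuous representatives. With $Du(x,y):=u(y)-u(x)$, the Beurling--Deny formula reads
\begin{equation}\label{BD}
\En(u,v)=\int_X\mathrm{d}\Gamma(u,v)+\frac12\iint Du\,Dv\dd J .
\end{equation}
Here $J$ is a symmetric Radon measure off the diagonal of $X\times X$. The energy measure $\Gamma$ of the strongly local part obeys the Leibniz rule, the chain rule and the Cauchy--Schwarz inequality. The form is strongly local if $J=0$. On a manifold, $\mathrm{d}\Gamma(u)=|\nabla u|^2\dd\m$ and the generator is $\Delta$.

Let $\F_\loc$ consist of the functions that agree with an element of $\F$ on each relatively compact open set. The algebra $\A:=\F_\loc\cap L^\infty_\loc$ contains the constants and is stable under composition with $C^1$ functions. For open $U\subset X$, let $\T(U)$ be the space of bounded elements of $\F$ with compact support in $U$. Then $\A\cdot\T(U)\subset\T(U)$.

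We write $G_\lambda$ for the resolvent and $(\mathbb X_t,\IP^x)$ for the associated Hunt process. The form is \emph{conservative} if $G_11=1$, that is, if the lifetime is almost surely infinite for a.e.\ starting point.

For a relatively compact open set $U$, let $\F(U)$ and $G^U_\lambda$ be the domain and the resolvent of the part of $\En$ on $U$, and let $\tau_U$ be the exit time. The function $g:=\lambda G^U_\lambda1\in\F(U)$ takes values in $[0,1]$ and satisfies
\begin{equation}\label{res}
\En(g,\phi)=\lambda\int(1-g)\phi\dd\m\quad(\phi\in\F(U)),\qquad 1-g(x)=\IE^x[e^{-\lambda\tau_U}]\quad\text{a.e.}
\end{equation}
It increases to $\lambda G_\lambda1$ as $U$ increases to $X$.

\section{Adapted exhaustions}\label{s3}

\begin{definition}
An \emph{exhaustion} is a continuous function $0\le\rho\in\F_\loc$ for which all the sets $B_r:=\{\rho<r\}$ are relatively compact. It is
\begin{itemize}
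\item \emph{adapted}, if for some $M\ge1$, as measures in $x$,
\[
\Gamma(\rho)+\int_{y\in X}\min\{1,(D\rho)^2\}\,J(\mathrm{d}x,\mathrm{d}y)\le M\m;
\]
\item \emph{intrinsic}, if $\Gamma(\rho)+\frac12\int_{y\in X}(D\rho)^2J(\mathrm{d}x,\mathrm{d}y)\le\m$;
\item of \emph{jump size at most} $s\in(0,\infty)$, if $|D\rho|\le s$ holds $J$-a.e.
\end{itemize}
\end{definition}

\begin{example}\label{exloc} \textbf{Strongly local spaces:} If $X$ is connected and intrinsically complete in the sense of \cite{GPSV}, the intrinsic distance from a point is an intrinsic exhaustion \cite{St}. This covers complete Riemannian manifolds, finite dimensional RCD spaces and Carnot groups.
\end{example}

\begin{example} \textbf{Jump processes:} Let $(X,d)$ be a proper metric space and $J=j(x,\mathrm{d}y)\m(\mathrm{d}x)$ a symmetric measure with $\sup_x\int\min\{1,d(x,y)^2\}j(x,\mathrm{d}y)<\infty$. Let $\F$ be the closure of the compactly supported Lipschitz functions. This is the setting of \cite{GHM}, and $d(o,\cdot)$ is adapted. For instance, any positive continuous weight $w$ on $\IR^n$ and any $0<\alpha<2$ give such a space, with
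\[
\m=w\dd x,\qquad J=\min\{w(x),w(y)\}\,|x-y|^{-n-\alpha}\dd x\dd y .
\]
Weighted graphs with an intrinsic metric and finite balls are further examples.
\end{example}

Let $\rho$ be adapted. Split $J=J'+J''$, where $J''$ is the restriction of $J$ to $\{|D\rho|>1\}$. Let $\En''$ be the part of (\ref{BD}) that comes from $J''$, and put $\En':=\En-\En''$. The marginals of $J''$ are at most $M\m$, so $\En''$ is bounded on $L^2(X,\m)$. Hence $(\En',\F)$ is a regular Dirichlet form. For this form, $\rho/\sqrt M$ is intrinsic and has finite jump size.

Formula (\ref{BD}) defines $\En(u,\phi)$ for $u\in\A$ and $\phi\in\T(X)$ in two cases: if $\rho$ has finite jump size, and if $\rho$ is adapted and $u$ is bounded. In either case we call $u$ \emph{$\lambda$-subharmonic in $U$} if
\[
\En(u,\phi)+\lambda\int u\phi\dd\m\le0\qquad\text{for all }0\le\phi\in\T(U).
\]
If $U$ is not mentioned, then $U=X$.

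For convex $\Theta\in C^2(\IR)$ and $0\le\phi\in\T(X)$ we have Kato's inequality
\begin{equation}\label{kato}
\En(\Theta(u),\phi)\le\En(u,\Theta'(u)\phi).
\end{equation}
Indeed, the local parts differ by $\int\Theta''(u)\phi\dd\Gamma(u)\ge0$. The integrands of the jump parts differ by
\[
\phi(y)\big[\Theta'(u(y))Du-D\Theta(u)\big]+\phi(x)\big[D\Theta(u)-\Theta'(u(x))Du\big]\ge0 .
\]

\section{A growth inequality for subharmonic functions}\label{s4}

All that we need to know about a single jump is contained in the next lemma.

\begin{lemma}\label{elem}
Let $q\ge2$ and $A,B,\alpha,\beta\ge0$, and put $I:=(B-A)(B^{q-1}\beta^2-A^{q-1}\alpha^2)$.

\emph{(a)} One has $\displaystyle I\ge-\frac{(\beta-\alpha)^2}{q-1}\cdot\frac{A^q+B^q}{2}$.

\emph{(b)} If $\alpha=e^{-\kappa a/2}$ and $\beta=e^{-\kappa b/2}$ with $\kappa>0$ and $|b-a|\le s$, then
\begin{equation}\label{theta}
I\ge-\theta\,(b-a)^2\,\frac{A^q\alpha^2+B^q\beta^2}{2},\qquad \theta:=\frac{\kappa^2e^{\kappa s/(q-1)}}{4(q-1)} .
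\end{equation}
\end{lemma}

\begin{proof}
(a) Put $A_t=A+t(B-A)$ and $\alpha_t=\alpha+t(\beta-\alpha)$. Completing the square gives
\begin{align*}
I&=\int_0^1\Big((q-1)A_t^{q-2}\alpha_t^2(B-A)^2+2A_t^{q-1}\alpha_t(B-A)(\beta-\alpha)\Big)\dd t\\
&\ge-\frac{(\beta-\alpha)^2}{q-1}\int_0^1A_t^q\dd t,
\end{align*}
and $A_t^q$ is convex in $t$.

(b) Put $P=A^{q-1}\alpha^2$ and $Q=B^{q-1}\beta^2$. We may assume $I<0$ and, by symmetry, $B>A$ and $P>Q$. Then $A>0$. With $\ell:=\log(B/A)>0$ we have
\[
0<\log(P/Q)=\kappa(b-a)-(q-1)\ell .
\]
Therefore
\[
\ell\le\frac{\kappa s}{q-1},\qquad \ell\log(P/Q)\le\frac{\kappa^2(b-a)^2}{4(q-1)} .
\]
Now $B-A\le B\ell$. Also $P-Q\le\frac12(P+Q)\log(P/Q)$, since the logarithmic mean is at most the arithmetic mean. Finally $B(P+Q)\le e^\ell(AP+BQ)$. These inequalities combine to (\ref{theta}).
\end{proof}

\begin{lemma}\emph{(Fixed exponent)}\label{fixed}
Let $\rho$ be intrinsic with jump size at most $s$. Let $\lambda>0$, and let $0\le u\in\A$ be $\lambda$-subharmonic in $B_R$. Let $q\ge2$, $\kappa>0$ and $0<\delta<1$ be such that the number $\theta$ in \emph{(\ref{theta})} is at most $(1-\delta)\lambda$. Then for $0<r<R$,
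\[
\int_{B_r}u^q\dd\m\le\frac{70}{\delta}\,e^{-\kappa(R-r-2s)}\int_{B_R}u^q\dd\m .
\]
\end{lemma}

\begin{proof}
Put $R_1=R-s-1/\kappa$. If $r>R_1$, the factor on the right exceeds $1$. So let $r\le R_1$.

Choose $\chi\in C^1(\IR,[0,1])$ with $\chi=1$ on $(-\infty,R_1]$, $\chi=0$ on $[R-s,\infty)$ and $|\chi'|\le2\kappa$. Put $\zeta(t)=\chi(t)e^{-\kappa t/2}$ and $\eta=\zeta(\rho)$. Since $\kappa^2\le4\lambda(q-1)$, we have for $t\ge R_1-s$
\begin{equation}\label{outer}
\frac{\zeta'(t)^2}{q-1}\le\frac{25\kappa^2}{4(q-1)}\,e^{-\kappa(R_1-s)}\le K:=70\lambda e^{-\kappa(R-2s)} .
\end{equation}
We test with $\phi=u^{q-1}\eta^2\in\T(B_R)$.

For the local part, the chain rule and the Cauchy--Schwarz inequality give
\[
\mathrm{d}\Gamma(u,\phi)\ge-\frac{u^q\zeta'(\rho)^2}{q-1}\dd\Gamma(\rho)\ge-H\dd\Gamma(\rho),\qquad H:=\theta u^q\eta^2+Ku^q1_{B_R}.
\]
Here we used $\zeta'=-\kappa\zeta/2$ on $(-\infty,R_1]$, and (\ref{outer}) elsewhere.

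For the jump part, we claim that $J$-a.e.
\[
Du\,D\phi\ge-(D\rho)^2\,\frac{H(x)+H(y)}2 .
\]
If $\rho(x),\rho(y)\le R_1$, this follows from Lemma \ref{elem}(b). If $\rho(x),\rho(y)\ge R-s$, then $D\phi=0$. In the remaining case both $\rho(x)$ and $\rho(y)$ lie in $(R_1-s,R)$, and the claim follows from Lemma \ref{elem}(a) and (\ref{outer}).

Since $J$ is symmetric and $\rho$ is intrinsic, we obtain $\En(u,\phi)\ge-\int H\dd\m$. Thus
\[
\lambda\int u^q\eta^2\dd\m\le-\En(u,\phi)\le(1-\delta)\lambda\int u^q\eta^2\dd\m+K\int_{B_R}u^q\dd\m .
\]
It remains to note that $\eta^2\ge e^{-\kappa r}$ on $B_r$.
\end{proof}

To vary the exponent, we record the volume growth along a convex polygon.

\begin{definition}
Let $\mu$ be a Radon measure. A \emph{ladder} for $\mu$ is a finite or infinite sequence $(r_k,f_k)_{k\ge0}$ with $0<r_0<r_1<\cdots$ and $\mu(B_{r_k})\le e^{f_k}$, whose slopes are positive and nondecreasing. Its \emph{steps} and \emph{slopes} are
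\[
L_k:=r_k-r_{k-1},\qquad \sigma_k:=(f_k-f_{k-1})/L_k\qquad(k\ge1).
\]
\end{definition}

\begin{lemma}\emph{(Change of exponent)}\label{change}
Let $(r_k,f_k)_{k=0}^n$ be a ladder for $\mu$, and let $u\ge0$ be measurable and bounded on $B_{r_n}$. Suppose that $1\le q_1\le\dots\le q_n$ and
\[
\int_{B_{r_{k-1}}}u^{q_k}\dd\mu\le e^{-a_k}\int_{B_{r_k}}u^{q_k}\dd\mu\qquad(1\le k\le n).
\]
Then
\[
\int_{B_{r_0}}u\dd\mu\le e^{f_0}\exp\Big(-\sum_{k=1}^n\frac{a_k-\sigma_kL_k}{q_k}\Big)\|u\|_{L^\infty(B_{r_n},\mu)} .
\]
\end{lemma}

\begin{proof}
Put $N_k(q)=\big(e^{-f_k}\int_{B_{r_k}}u^q\dd\mu\big)^{1/q}$. The measure $e^{-f_k}\mu$ has mass at most one on $B_{r_k}$. So $N_k(q)$ is nondecreasing in $q$, and it is bounded by the essential supremum of $u$ on $B_{r_k}$. With $q_0=1$, the hypothesis gives
\[
N_{k-1}(q_{k-1})\le N_{k-1}(q_k)\le e^{-(a_k-\sigma_kL_k)/q_k}N_k(q_k).
\]
Iterate from $k=1$ to $k=n$.
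\end{proof}

\begin{theorem}\emph{(Growth inequality)}\label{growth}
Let $\rho$ be intrinsic with jump size at most $s$, and let $0<\eps<1$. There is $c=c(\eps,s)>0$ with the following property. Let $(r_k,f_k)_{k=0}^n$ be a ladder for $\m$ and let $\lambda>0$, with
\begin{equation}\label{cond}
\min\{L_k,\sigma_kL_k\}\ge1/c\quad(1\le k\le n),\qquad \lambda\le c\min\{\sigma_1,\sigma_1^2\}.
\end{equation}
Then every $0\le u\in\A$ which is $\lambda$-subharmonic in $B_{r_n}$ satisfies
\[
\int_{B_{r_0}}u\dd\m\le e^{f_0}\exp\Big(-(1-\eps)\lambda\sum_{k=1}^n\frac{L_k}{\sigma_k}\Big)\|u\|_{L^\infty(B_{r_n})} .
\]
\end{theorem}

\begin{proof}
Put $\lambda'=(1-\eps/2)\lambda$ and
\[
q_k=\sigma_k^2/\lambda',\qquad\kappa_k=2\sigma_k .
\]
The $q_k$ are nondecreasing, and $q_k\ge1/c\ge2$ if $c\le1/2$. Moreover $\kappa_k/(q_k-1)\le4\lambda'/\sigma_k\le4c$. The number $\theta$ that belongs to $q_k$ and $\kappa_k$ is therefore at most $\lambda'e^{4cs}/(1-c)$. For small $c$ this is at most $(1-\eps/4)\lambda$.

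By Lemma \ref{fixed}, the hypothesis of Lemma \ref{change} holds with
\[
a_k=2\sigma_k(L_k-2s)-\log(280/\eps).
\]
By (\ref{cond}), and again for small $c$,
\[
a_k-\sigma_kL_k\ge\sigma_kL_k\big(1-4cs-c\log(280/\eps)\big)\ge(1-\eps/2)\sigma_kL_k .
\]
Hence $(a_k-\sigma_kL_k)/q_k\ge(1-\eps)\lambda L_k/\sigma_k$.
\end{proof}

The last lemma of this section produces ladders. It requires no regularity of the volume.

\begin{lemma}\label{ladder}
Let $\gamma>0$, and suppose that $\int^\infty(r/\log\mu(B_r))^\gamma\dd r=\infty$. Then $\mu$ has an infinite ladder with $L_k\to\infty$, $\sigma_k\to\infty$ and $\sum_kL_k\sigma_k^{-\gamma}=\infty$.
\end{lemma}

\begin{proof}
For $j\ge0$ put $v_j=\max\{\log\mu(B_{2^j}),1\}$ and $b_j=v_j+2^{j(1+1/\gamma)}$. The hypothesis gives $\sum2^j(2^j/v_j)^\gamma=\infty$. Since
\[
2^j(2^j/b_j)^\gamma\ge2^{-\gamma}\min\{2^j(2^j/v_j)^\gamma,1\},
\]
we also have $\sum2^j(2^j/b_j)^\gamma=\infty$.

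The $b_j$ increase strictly and $b_j/2^j\to\infty$. So the lower convex hull of the points $(2^j,b_j)$ has infinitely many vertices $(r_k,f_k)$. They form a ladder with $\sigma_k\to\infty$ and $L_k\ge r_k/2$.

If $r_{k-1}<2^j\le r_k$, then $b_j\ge\sigma_k(2^j-r_{k-1})\ge\sigma_k2^{j-1}$. The sum of $2^j(2^j/b_j)^\gamma$ over these $j$ is therefore at most $2^{1+\gamma}L_k\sigma_k^{-\gamma}$.
\end{proof}

\section{The volume test and the rate of escape}\label{s5}

\begin{theorem}\emph{(Volume test)}\label{main}
Let $(\En,\F)$ be a regular Dirichlet form without killing. Suppose that it has an adapted exhaustion which satisfies \emph{(\ref{test})}.

\emph{(a)} If $\lambda>0$, every bounded $\lambda$-subharmonic function is nonpositive.

\emph{(b)} The form is conservative.
\end{theorem}

\begin{proof}
(a) Let $u$ be bounded and $\lambda$-subharmonic. Assume first that $u\ge0$, and that $\rho$ is intrinsic with finite jump size. Take the ladder of Lemma \ref{ladder} with $\gamma=1$. After finitely many of its terms are removed, (\ref{cond}) holds with $\eps=1/2$. Letting $n\to\infty$ in Theorem \ref{growth} gives $u=0$ on $B_{r_0}$. We can make $r_0$ as large as we like, so $u=0$.

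In the general case, suppose that the essential supremum of $u$ is positive, and normalize it to be $1$. Choose $0<\eps<1$ with $\lambda(1-\eps)-M\eps\ge\lambda/2$. If $0\le\psi\in\T(X)$ vanishes on $\{u\le1-\eps\}$, then
\[
\En''(u,\psi)=\iint\psi(x)\big(u(x)-u(y)\big)\dd J''\ge-M\eps\int\psi\dd\m .
\]
Hence $\En'(u,\psi)\le-\frac\lambda2\int\psi\dd\m$.

Let $\Theta(t)=(t-1+\eps)_+^3$, and note that $\Theta\le\Theta'$ on $(-\infty,1]$. For $0\le\phi\in\T(X)$, inequality (\ref{kato}) for $\En'$ gives
\[
\En'(\Theta(u),\phi)\le\En'(u,\Theta'(u)\phi)\le-\frac\lambda2\int\Theta(u)\phi\dd\m .
\]
So $\Theta(u)$ is bounded, nonnegative, nonzero and $(\lambda/2)$-subharmonic for $\En'$. Condition (\ref{test}) is unchanged when $\rho$ is replaced by $\rho/\sqrt M$. This contradicts the first case.

(b) Put $g_R=G_1^{B_R}1$ and $g=G_11$. Let $\eta\in\F\cap C_c(X)$. By (\ref{BD}) and (\ref{res}),
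\begin{align*}
\En(\eta g_R)&=\En(g_R,\eta^2g_R)+\int g_R^2\dd\Gamma(\eta)+\frac12\iint g_R(x)g_R(y)(D\eta)^2\dd J\\
&\le\|\eta\|_2^2+\En(\eta).
\end{align*}
Thus $\eta g_R\to\eta g$ weakly in $\F$ as $R\to\infty$, and $g\in\A$.

Given $\phi\in\T(B_r)$, choose $\eta=1$ on $B_{r+2}$. Then $\En'(g_R,\phi)=\En'(\eta g_R,\phi)\to\En'(g,\phi)$. Also $\En''(g_R,\phi)\to\En''(g,\phi)$ by dominated convergence. So (\ref{res}) passes to the limit. Since $\En(1,\phi)=0$, the function $1-g\ge0$ is bounded and $1$-subharmonic. By (a), it vanishes.
\end{proof}

We now use the exact constant in Theorem \ref{growth}. Write $\tau_R:=\tau_{B_R}$.

\begin{theorem}\emph{(Rate of escape)}\label{escape}
Let $\rho$ be intrinsic with finite jump size. Let $f\colon[0,\infty)\to\IR$ be nondecreasing, with $\m(B_r)\le e^{f(r)}$ for all $r$. Assume one of the following:
\begin{itemize}
\item[(i)] $f$ is convex, its right derivative satisfies $f'(0)>0$, and the function $T(R):=\int_0^R\mathrm{d}r/f'(r)$ tends to infinity;
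\item[(ii)] $f(R)/\log\log R\to\infty$, and $T(R):=R^2/f(R)$.
\end{itemize}
Then for a.e.\ $x\in X$,
\[
\liminf_{R\to\infty}\frac{\tau_R}{T(R)}\ge1\qquad\IP^x\text{-almost surely.}
\]
\end{theorem}

\begin{proof}
Fix $r_0>0$ and $0<\eps<1/2$, and put $\IP=\int_{B_{r_0}}\IP^x\dd\m(x)$. Consider radii $r_0<\dots<r_n$ and a number $\lambda>0$ such that $(r_k,f(r_k))$ is a ladder satisfying (\ref{cond}). Put $t=\sum L_k/\sigma_k$.

By (\ref{res}), the function $\IE^x[e^{-\lambda\tau_{r_n}}]$ is $\lambda$-subharmonic in $B_{r_n}$, and it is at most $1$. Markov's inequality and Theorem \ref{growth} give
\begin{equation}\label{tail}
\IP\big(\tau_{r_n}\le(1-2\eps)t\big)\le e^{f(r_0)}e^{-\eps\lambda t}.
\end{equation}

(i) Take $r_k=r_0+kL$. Since $\sigma_k\ge f'(0)$, a large $L$ and a small $\lambda$ ensure (\ref{cond}) for all $n$. Since $\sigma_k\le f'(r_k)$, we have $t\ge T(r_{n+1})-T(r_1)$.

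For a large integer $j$, let $n(j)$ be the largest $n$ with $T(r_n)\le j$. For this $n$ we have $t\ge j-T(r_1)$. By (\ref{tail}) and the Borel--Cantelli lemma, $\IP$-a.e.\ path satisfies
\[
\tau_{r_{n(j)}}>(1-2\eps)(j-T(r_1))\qquad\text{for all large }j.
\]
If $j\le T(R)<j+1$, then $\tau_R\ge\tau_{r_{n(j)}}$. So the lower limit is at least $1-2\eps$.

(ii) Take $n=1$, $r_1=R$ and $\lambda=c\min\{\sigma_1,\sigma_1^2\}$. For large $R$, condition (\ref{cond}) holds. Moreover $t=(1+o(1))T(R)$, and
\[
\lambda t=c\min\{R-r_0,\,f(R)-f(r_0)\}.
\]
Thus $\lambda t/\log\log R\to\infty$, and the bounds (\ref{tail}) are summable along $R_j=(1+\eps)^j$. For $R_j\le R\le R_{j+1}$ we have $\tau_R\ge\tau_{R_j}$ and $T(R)\le(1+\eps)^2T(R_j)$. So the lower limit is at least $(1-2\eps)(1+\eps)^{-2}$.

In both cases, let $\eps\to0$ and $r_0\to\infty$ along sequences.
\end{proof}

\begin{example}
For large $r$ and $t\to\infty$, Theorem \ref{escape} gives the following almost sure bounds:
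\begin{align*}
\m(B_r)\le Cr^N&\quad\Longrightarrow\quad\limsup\rho(\mathbb X_t)/\sqrt{t\log t}\le\sqrt{N/2},\\
\m(B_r)\le Ce^{hr}&\quad\Longrightarrow\quad\limsup\rho(\mathbb X_t)/t\le h,\\
\m(B_r)\le Ce^{ar^2}&\quad\Longrightarrow\quad\limsup t^{-1}\log\rho(\mathbb X_t)\le2a .
\end{align*}
\end{example}

\section{Keller--Osserman theorem and the $p$-Laplacian}\label{s6}

The proof above makes no use of a heat equation, and so it extends to nonlinear problems. In this section $X$ is a complete connected Riemannian manifold and $\rho$ is the distance from a point. We write $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$, where $1<p<\infty$.

\begin{theorem}\label{KO}
Suppose that
\begin{equation}\label{ptest}
\int^\infty\Big(\frac r{\log\m(B_r)}\Big)^{1/(p-1)}\dd r=\infty .
\end{equation}
Let $\Phi\colon\IR\to\IR$ be continuous, nondecreasing, and positive on $(0,\infty)$. Let $u\in W^{1,p}_\loc\cap L^\infty_\loc$ satisfy $\Delta_pu\ge\Phi(u)$ weakly. Then $u\le0$ in each of the following cases:

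\emph{(a)} $u$ is bounded above;

\emph{(b)} $\Phi(t)/t^{p-1}$ is nondecreasing on $(0,\infty)$, and $\int^\infty(t\Phi(t))^{-1/p}\dd t<\infty$.
\end{theorem}

The integral condition in (b) is that of Keller and Osserman. For $p=2$ and $a>1$, the theorem says that $\Delta u\le|u|^{a-1}u$ implies $u\ge0$ whenever (\ref{test}) holds. On $\IR^n$ this form of positivity preservation is due to Brezis \cite{Br}.

\begin{proof}
We shall use twice that for $y,z\ge0$ and $q>0$,
\begin{equation}\label{young}
py^{p-1}z-qy^p\le\big((p-1)/q\big)^{p-1}z^p .
\end{equation}
All test functions will vanish on $\{u\le0\}$. So in case (b) we may replace $\Phi(t)$ by $\min\{\Phi(t),t^p\}$ for $t>0$, which preserves the hypotheses.

Suppose that $\m(\{u>t_0\})>0$ for some $t_0>0$. Put
\[
v=\int_{t_0}^{\max\{u,t_0\}}\Phi(t)^{-1/(p-1)}\dd t,\qquad\mathrm{d}\mu=1_{\{u>t_0\}}\Phi(u)\dd\m .
\]

\emph{Step 1: $v$ is bounded, and there are $C,d\ge0$ with $\mu(B_r)\le C\m(B_{r+d})$ for all $r$.} This is clear in case (a).

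In case (b), put $\lambda_j=\Phi(2^j)/2^{j(p-1)}$ for $j\ge0$. The integral condition gives $\sum\lambda_j^{-1/p}<\infty$. In particular, for large $t$ we have $\Phi(t)\ge t^{p-1}$, and hence $\Phi(t)^{-1/(p-1)}\le(t\Phi(t))^{-1/p}$. So $v$ is bounded.

Put $w_j=(u-2^j)_+$, so that $\Phi(u)w_j\ge\lambda_jw_j^p$. Let $\eta\ge0$ be Lipschitz with compact support. Testing with $w_j\eta^p$ and using (\ref{young}) gives
\[
\lambda_j\int w_j^p\eta^p\dd\m\le(p-1)^{p-1}\int w_j^p|\nabla\eta|^p\dd\m .
\]
With $d_j=4((p-1)^{p-1}/\lambda_j)^{1/p}$ and a linear cut-off, it follows that
\[
4\|w_j\|_{L^p(B_r)}\le\|w_j\|_{L^p(B_{r+d_j})}\qquad\text{for all }r>0.
\]
Put $d=\sum d_j<\infty$. Fix $r$, and put
\[
V=\m(B_{r+d}),\qquad A_j=\|w_j\|_{L^p(B_{r+d_0+\dots+d_{j-1}})}.
\]
Since $w_j\le w_{j+1}+2^j$, we get $4A_j\le A_{j+1}+2^jV^{1/p}$. Since $u$ is locally bounded, $A_j=0$ for large $j$. Hence $A_0\le V^{1/p}/2$, and $\mu(B_r)\le\int_{B_r}u_+^p\dd\m\le2^pV$.

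\emph{Step 2.} On $\{u>t_0\}$ we have $|\nabla u|^{p-2}\nabla u=\Phi(u)|\nabla v|^{p-2}\nabla v$. For $q\ge1$, testing with $v^q\eta^p$ and using (\ref{young}) gives
\begin{align*}
\int v^q\eta^p\dd\mu&\le\int v^{q-1}\Big(p\,(\eta|\nabla v|)^{p-1}v|\nabla\eta|-q\,(\eta|\nabla v|)^p\Big)\dd\mu\\
&\le\Big(\frac{(p-1)\|v\|_\infty}q\Big)^{p-1}\int v^q|\nabla\eta|^p\dd\mu .
\end{align*}
So there is $c>0$, independent of $q$, such that $\int_{B_r}v^q\dd\mu$ is multiplied by at least $e$ whenever $r$ is increased by $1/\kappa$, where $\kappa=cq^{(p-1)/p}$. Therefore
\[
\int_{B_r}v^q\dd\mu\le e^{1-\kappa(R-r)}\int_{B_R}v^q\dd\mu\qquad(r<R).
\]

By Step 1, $\mu$ satisfies (\ref{ptest}). Take the ladder of Lemma \ref{ladder} for $\mu$, with $\gamma=1/(p-1)$, and put $q_k=(2\sigma_k/c)^{p/(p-1)}$. After removing finitely many terms, we have $q_k\ge1$, $\sigma_kL_k\ge2$ and $\int_{B_{r_0}}v\dd\mu>0$.

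Lemma \ref{change} now applies with $a_k=2\sigma_kL_k-1$. The quantity $(a_k-\sigma_kL_k)/q_k$ is at least a fixed positive multiple of $L_k\sigma_k^{-\gamma}$, and the sum of these terms diverges. As $v$ is bounded, $\int_{B_{r_0}}v\dd\mu=0$. This is a contradiction.
\end{proof}

\section{The BMS conjecture for $q=1$ and $q=\infty$}\label{s7}

In this section $\En$ is strongly local and $\rho$ is an intrinsic exhaustion. Fix $\nu>2$, and let $S(r)\in[1,\infty]$ be the least constant with
\[
\|v\|_{2\nu/(\nu-2)}^2\le S(r)\big(\En(v)+\|v\|_2^2\big)\qquad\text{for all }v\in\F(B_r).
\]
It measures the ultracontractivity of $B_r$, which is one of the qualitative hypotheses in \cite{GPSV}. The counterpart of (\ref{test}) for $q=1$ is
\begin{equation}\label{stest}
\int^\infty\frac{r\dd r}{\log S(r)}=\infty .
\end{equation}
Since $S$ is nondecreasing, (\ref{stest}) implies that $S(r)$ is finite for all $r$.

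\begin{theorem}\emph{($L^1$-Liouville theorem)}\label{L1}
Assume \emph{(\ref{stest})}. Let $\lambda\ge0$, and let $0\le u\in\A\cap L^1(X,\m)$ be $\lambda$-subharmonic. Then $\Gamma(u)=0$. If $\lambda>0$, then $u=0$.
\end{theorem}

\begin{proof}
We begin with Moser's iteration. For $q\ge2$ and a cut-off function $\eta$, testing with $u^{q-1}\eta^2$ gives $\En(\eta u^{q/2})\le10\int u^q\dd\Gamma(\eta)$. Write $S=S(r+1)$. For $r\le a<b\le r+1$ it follows that
\[
\|u\|_{L^{q\nu/(\nu-2)}(B_a)}\le\big(CS(b-a)^{-2}\big)^{1/q}\|u\|_{L^q(B_b)} .
\]
Iteration from $q=2$ yields
\begin{align*}
\|u\|_{L^\infty(B_a)}&\le CS^{\nu/4}(b-a)^{-\nu/2}\|u\|_{L^2(B_b)}\\
&\le\tfrac12\|u\|_{L^\infty(B_b)}+CS^{\nu/2}(b-a)^{-\nu}\|u\|_1 .
\end{align*}
The first term is absorbed in the usual way, since $u$ is locally bounded. Hence $\|u\|_{L^\infty(B_r)}\le C_\nu S(r+1)^{\nu/2}\|u\|_1$. By (\ref{stest}), the function $\Lambda(r):=\log(e+\|u\|_{L^\infty(B_{2r})})\ge1$ therefore satisfies
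\begin{equation}\label{sum}
\sum_j4^j/\Lambda(2^j)=\infty .
\end{equation}

Fix $r$ and write $\Lambda=\Lambda(r)$. For $0<t\le e^\Lambda$ put
\[
w_0(t)=\frac t{1+t},\qquad w_1(t)=\frac\Lambda{2\Lambda-\log t} .
\]
Then $w_1^2/w_1'=\Lambda t$. Also $w_0\le2w_1$. Indeed, $w_1\ge1/2$ for $t\ge1$, while for $t\le1$ we have $w_1\ge(2-\log t)^{-1}$ and $t(2-\log t)\le2$.

Let $\eta$ be a $C^1$ function of $\rho$ with values in $[0,1]$ and slope at most $2/r$. We choose it equal to $1$ on $B_r$ and with compact support in $B_{2r}$. For $0<\eps<1$, test with $w\eta^2$, where $w=w_0(u)+w_1(u+\eps)\le3w_1(u+\eps)$. By the Cauchy--Schwarz inequality,
\[
2\int w\eta\dd\Gamma(u,\eta)+\int w_1'(u+\eps)\eta^2\dd\Gamma(u)\ge-9\Lambda\int(u+\eps)\dd\Gamma(\eta).
\]
Letting $\eps\to0$, we obtain
\[
Z(r):=\int_{B_r}w_0'(u)\dd\Gamma(u)+\lambda\int_{B_r}u\,w_0(u)\dd\m\le\frac{36\Lambda(r)}{r^2}\int_{B_{2r}\setminus B_r}u\dd\m .
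\]
Thus $\sum_jZ(2^j)4^j/\Lambda(2^j)\le36\|u\|_1$. Since $Z$ is nondecreasing, (\ref{sum}) forces $Z=0$.
\end{proof}

We now pass to functions that are only locally integrable, using the terminology of \cite{GPSV}. A space is $L^q$-positivity preserving if every locally $1$-shift excessive $u\in L^q(X,\m)$ is nonnegative. Riemannian manifolds are locally smoothing, and on them this agrees with the definition in the introduction \cite[Proposition 4.3]{GPSV}.

The one fact we need is the following consequence of \cite[Lemma 4.7, Theorems 4.8 and 5.3]{GPSV}. \emph{On a locally smoothing space, the negative part of a locally $1$-shift excessive function belongs to $\A$ and is $1$-subharmonic.}

\begin{theorem}\emph{(BMS conjecture at the endpoints)}\label{bms}
Let $X$ be a connected, locally smoothing and intrinsically complete strongly local Dirichlet space. Let $B_r$ be the intrinsic balls about a point.

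\emph{(a)} If \emph{(\ref{test})} holds, then $X$ is $L^\infty$-positivity preserving.

\emph{(b)} If \emph{(\ref{stest})} holds for some $\nu>2$, then $X$ is $L^1$-positivity preserving.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main}(a), respectively Theorem \ref{L1}, to the negative part, with the exhaustion of Example \ref{exloc}.
\end{proof}

Part (a) is close to Sturm's theorem, and on manifolds it follows from \cite{Gr1,BM}. We have included it to show the symmetry between the endpoints. Part (b) contains the results of \cite{Li,MV} on $L^1$ mentioned in the introduction, with a weaker curvature condition.

\begin{corollary}
Let $X$ be a complete connected Riemannian manifold. Suppose that $\mathrm{Ric}\ge-K(r)^2$ on $B_r$, where $K\ge1$ is nondecreasing and $\int^\infty\mathrm{d}r/K(r)=\infty$. Then $X$ is $L^q$-positivity preserving for all $1\le q\le\infty$, and every nonnegative integrable subharmonic function on $X$ is constant.
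\end{corollary}

\begin{proof}
Let $\nu=\max\{\dim X,3\}$. Volume comparison and the local Sobolev inequality \cite[Theorem 3.1]{SC} bound $\log\m(B_r)$ and $\log S(r)$ by $CrK(Cr)$ for $r\ge1$. So (\ref{test}) and (\ref{stest}) hold, and Theorem \ref{bms} gives the cases $q=\infty$ and $q=1$. The case $1<q<\infty$ is in \cite{PVV}. Nonnegative subharmonic distributions belong to $\A$ \cite{PVV}, so the last claim follows from Theorem \ref{L1}.
\end{proof}

\appendix
\section{Optimality}

Let $X=[0,\infty)$ and $\m=\omega\dd r$, where $\omega$ and $1/\omega$ are locally bounded. Let $\En(u)=\int u'^2\dd\m$, with the closure of the compactly supported Lipschitz functions as its domain. Then $\rho(r)=r$ is an intrinsic exhaustion, and
\[
\IE^x[\tau_R]=\int_x^R\frac{\m(B_r)}{\omega(r)}\dd r .
\]
If $\omega=\psi'e^\psi$ with $\psi$ increasing, this gives
\begin{equation}\label{model}
\m(B_r)\le e^{\psi(r)},\qquad\IE^x[\tau_R]\le\int_0^R\frac{\mathrm{d}r}{\psi'(r)} .
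\end{equation}
For convex $f$ with $f'(0)>0$ we shall use that $1/f'(r)\le r/(f(r)-f(0))$.

\begin{example} \textbf{The volume tests:} Let $f$ be convex with $f'(0)>0$, and take $\psi=f$. If $\int^\infty r\dd r/f<\infty$, the lifetime has finite expectation by (\ref{model}). So Theorem \ref{main} is optimal.

If $\int^\infty(r/f)^{1/(p-1)}\dd r<\infty$, then $u(r)=\int_0^r(\m(B_t)/\omega(t))^{1/(p-1)}\dd t$ is bounded and solves $\omega^{-1}(\omega|u'|^{p-2}u')'=1$. So (\ref{ptest}) is optimal in the weighted setting, to which the proof of Theorem \ref{KO} applies without change.
\end{example}

\begin{example} \textbf{The rate of escape:} In case (i) of Theorem \ref{escape}, take $\psi=f$.

In case (ii), let $f$ be concave, and let $\psi\le f$ be its piecewise linear interpolation at points $0=R_0<R_1<\cdots$. If these increase fast enough, then $\int_0^{R_k}\mathrm{d}r/\psi'=(1+o(1))R_k^2/f(R_k)$.

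In both cases, (\ref{model}) and Fatou's lemma give $\IE^x[\liminf\tau_R/T(R)]\le1$. So the lower limit in Theorem \ref{escape} equals $1$ almost surely.
\end{example}

\begin{example} \textbf{The test for $q=1$:} Let $f\ge0$ be convex, with $f'(0)>0$ and $\int^\infty r\dd r/f<\infty$. Take $\omega=e^{-f}$. The unweighted Sobolev inequality gives $S(r)\le Ce^{f(r)}$.

Let $u>0$ solve $(\omega u')'=\omega u$ with $u(0)=1$ and $u'(0)=0$. Then $Y(r):=\int_0^ru\dd\m=\omega(r)u'(r)$ satisfies
\[
Y'\le\omega+hY,\qquad h(r):=e^{-f(r)}\int_0^re^{f(t)}\dd t .
\]
By Fubini's theorem and convexity, $\int_0^\infty h\dd r\le\int_0^\infty\mathrm{d}r/f'<\infty$. Gronwall's lemma shows that $Y$ is bounded. So $u$ is positive, integrable and $1$-subharmonic, and (\ref{stest}) is optimal.
\end{example}

\end{document}
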